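\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\alph*)}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\FPdim}{FPdim}
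\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Cf}{Cf}
\DeclareMathOperator{\im}{im}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\ad}{\mathrm{ad}}

\title[The localizable objects of a braided fusion category]{The localizable objects of a braided fusion category}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{18M20, 18M15, 20F36, 16T25, 16R10}
\keywords{braided fusion category, Yang--Baxter operator, localization, weak integrality, commutative algebra, Property F}

\begin{document}

\begin{abstract}
A localization of an object $X$ of a braided fusion category is a Yang--Baxter operator for which braids satisfy exactly the same linear relations as they do on the tensor powers of $X$. Rowell and Wang conjectured that a simple object $X$ has a localization if and only if $\FPdim(X)^2$ is an integer, and Galindo recently proved that this condition is sufficient. We prove that it is necessary, which completes the proof of the conjecture. More generally, an arbitrary nonzero object has a localization if and only if the fusion subcategory that it generates is weakly integral, and it has a unitary localization if and only if this subcategory is also unitarizable. The same method shows that every braided fusion category with finite braid group images is weakly integral, with no pivotality, nondegeneracy or pseudo-unitarity hypothesis.
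\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Braid group representations enter quantum computation from two sides. A system of anyons is described by a braided fusion category $\cC$, always over $\C$ in this paper, and exchanging $n$ anyons of type $X$ gives an algebra homomorphism
\[
\rho^X_n\colon\C B_n\longrightarrow\End_\cC(X^{\otimes n}),
\]
in which the generator $\sigma_i$ of the braid group $B_n$ acts by the braiding $c_{X,X}$ in positions $i$ and $i+1$. A quantum circuit acts instead on the tensor powers of a vector space $W$. There the natural source of braid group representations is a \emph{Yang--Baxter operator}: an automorphism $R$ of $W\otimes W$ such that letting $\sigma_i$ act by $R$ in positions $i$ and $i+1$ defines homomorphisms $\rho^R_n\colon\C B_n\to\End(W^{\otimes n})$.

Rowell and Wang introduced localizations in order to compare the two constructions \cite{RW12}; see also \cite[Definition~1.2]{GHR13}. A \emph{localization} of $X$ is a Yang--Baxter operator $R$ on a nonzero finite-dimensional space $W$ such that $\ker\rho^R_n=\ker\rho^X_n$ for all $n\geq2$. It is \emph{unitary} if $R$ is unitary for an inner product on $W$. An object $X$ is \emph{weakly integral} if the square of its Frobenius--Perron dimension $\FPdim(X)$ is an integer, and a fusion category $\cC$ is \emph{weakly integral} if $\FPdim(\cC)$ is an integer.

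\begin{conjecture}[Rowell--Wang {\cite[Conjecture~4.1]{RW12}, \cite[Conjecture~6.3]{RW18}}]\label{conj:RW}
A simple object of a braided fusion category has a localization if and only if it is weakly integral. If the category is unitary, the same condition is equivalent to the existence of a unitary localization.
\end{conjecture}

Galindo proved that every nonzero weakly integral object has a localization, which is unitary when the category is \cite[Theorem~1.2]{Gal26}. The converse is left open there. It was known when the braids span $\End_\cC(X^{\otimes n})$ for all $n$ \cite[Theorem~4.5]{RW12}, \cite[Theorem~6.3]{GHR13}. Under this hypothesis the algebras $A_n:=\rho^X_n(\C B_n)$ have an eventually periodic Bratteli diagram, to which the Perron--Frobenius theorem applies. In general $A_n$ is a proper subalgebra, its number of simple modules can be unbounded, and a localization says nothing directly about the morphisms outside $A_n$. Galindo also observed that $\one\oplus\sigma$, where $\sigma$ is the Ising anyon, has a localization without being weakly integral. A criterion for all objects must therefore take a different form.

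\subsection*{The classification theorem}
We write $\langle X\rangle$ for the fusion subcategory generated by $X$. A fusion category is \emph{unitarizable} if it is tensor equivalent to a unitary one.

\begin{theorem}\label{thm:classification}
Let $X$ be a nonzero object of a braided fusion category.
\begin{enumerate}
\item The object $X$ has a localization if and only if $\langle X\rangle$ is weakly integral, that is, if and only if every simple constituent of $X$ is weakly integral.
\item The object $X$ has a unitary localization if and only if $\langle X\rangle$ is weakly integral and unitarizable.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:RW}
Conjecture~\textup{\ref{conj:RW}} is true.
\end{corollary}

The sufficiency in Theorem~\ref{thm:classification} is a short extension of Galindo's construction. The rest of the paper is about necessity.

\subsection*{The main construction}
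The algebras $A_n$ are semisimple by a theorem of Godfard \cite{God25}. Their idempotents define a semisimple braided category $\cP$, graded by the number of strands, with a faithful braided functor $a\mapsto X_a$ to $\cC$ (Subsection~\ref{subsec:braids}). The category $\cP$ is built from braids alone, and its objects of positive degree have no duals. We show that, next to a suitable fixed object, it nevertheless contains all the powers of a sum of objects $Y\otimes Y^*$, on a number of strands that does not grow with the power.

By de-equivariantization it is enough to treat \emph{reduced} categories, in which the only possible transparent simple object other than $\one$ is a fermion $\psi$ (Subsection~\ref{subsec:transparent}).

\begin{theorem}\label{thm:main}
Let $X$ be a nonzero object such that $\cC=\langle X\rangle$ is reduced. Let $Y_1,\dots,Y_t$ be the simple constituents of $X$, taken up to isomorphism and up to tensoring with $\psi$, and put $Z:=\bigoplus_iY_i\otimes Y_i^*$. There are nonzero objects $e_0,e_1,e_2,\dots$ of $\cP$, all homogeneous of the same degree, such that for all $k,l\geq0$
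\begin{equation}\label{eq:main}
X_{e_k}\cong X_{e_0}\otimes Z^{\otimes k}\ \text{ in }\cC,\qquad e_k\otimes e_l\cong e_0\otimes e_{k+l}\ \text{ in }\cP .
\end{equation}
\end{theorem}

A localization assigns to each nonzero object $a$ of $\cP$ a positive integer $\chi(a)$, additively and multiplicatively. By \eqref{eq:main}, the numbers $\chi(e_k)$ form a geometric progression with rational ratio. Since there are finitely many simple objects in each degree, this ratio must be $\FPdim(Z)$, and weak integrality follows. This last comparison takes the place of the Perron--Frobenius argument of \cite{RW12}.

To prove Theorem~\ref{thm:main} we study the braided symmetric algebra $S$ of $X\boxtimes X^*$ in $\cC\boxtimes\cC^{\rev}$. It is a categorical version of the bialgebra of Faddeev, Reshetikhin and Takhtajan \cite{FRT90}; related algebras of braid coinvariants occur in the theory of Hurwitz spaces \cite{EVW16,ES26}. If $X$ is a vector space, then $S$ is the ring of polynomial functions on $\End(X)$, and $\cP$ is the category of polynomial representations of $\mathrm{GL}(X)$. The proof follows this picture in three steps.

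First, we prove a Nullstellensatz and a finite generation theorem for commutative algebras in any braided fusion category. For symmetric categories, results of this kind are in \cite{Ven16,CEO23}. Second, we use them to find an object of $\cP$ whose coefficients vanish on the singular matrices. It plays the role of the determinant, and tensoring with it clears the denominators of $X^*$. Third, we show that the coefficients of $Z$ are locally constant on the invertible matrices, so that a single denominator serves for all the powers of $Z$.

\subsection*{Bounded and finite braid group images}
We say that $X$ has \emph{bounded} (respectively \emph{finite}) \emph{images} if $\rho^X_n(B_n)$ is a bounded (respectively finite) subset of $\End_\cC(X^{\otimes n})$ for each $n$. The Property~F conjecture of Naidu and Rowell states that all objects of $\cC$ have finite images if and only if $\cC$ is weakly integral \cite{NR11}. The implication from finite images to weak integrality was recently proved, under additional hypotheses, by Li and Ruan \cite{LR26} and by Asher, Berean-Dutcher, C\'ordova, Parra-Martinez and Tuddenham \cite{ABCPT26}. Their results cover the nondegenerate pivotal categories, the categories with a pseudo-unitary Galois conjugate, and the pivotal categories that satisfy a sign condition on transparent objects \cite[Theorems~1.1 and~5.3, Corollary~5.4]{ABCPT26}. We remove these hypotheses.

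\begin{theorem}\label{thm:bounded}
Let $X$ be a nonzero object of a braided fusion category.
\begin{enumerate}
\item The object $X$ has bounded images if and only if $\langle X\rangle$ is unitarizable.
\item If $X$ has finite images, then $\langle X\rangle$ is weakly integral and $X$ has a unitary localization.
\end{enumerate}
\end{theorem}

We do not prove the other implication of the Property~F conjecture. It is known for weakly group-theoretical categories \cite[Theorem~7.2]{GN21}.

Section~\ref{sec:prelim} collects the results that we quote. Section~\ref{sec:algebras} is about commutative algebras, Section~\ref{sec:coefficients} is about the algebra $S$, and Section~\ref{sec:Z} proves Theorem~\ref{thm:main}. Section~\ref{sec:sufficiency} constructs localizations of objects that are not simple. Section~\ref{sec:unitary} treats unitarity and ends with the proofs of Theorems~\ref{thm:classification} and~\ref{thm:bounded}.

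%======================================================================
\section{Preliminaries}\label{sec:prelim}

Our general reference is \cite{EGNO15}. Associativity and unit constraints are suppressed, and identity morphisms inside tensor products are written $1$.

\subsection{Fusion categories}\label{subsec:fusion}
The left dual $V^*$ comes with $\ev\colon V^*\otimes V\to\one$ and $\coev\colon\one\to V\otimes V^*$, and ${}^*V$ is the right dual. The dual of a morphism $f$ is $f^*$; adjoints in unitary categories are written $f^\dagger$. A \emph{mate} of a morphism is its image under a duality adjunction. We put $d_V:=\FPdim(V)$, which is an algebraic integer. If $d_V$ is an integer, so is the dimension of every direct summand of $V$ \cite[Lemma~3.5.6]{EGNO15}. For $V\neq0$, the simple objects of $\langle V\rangle$ are the simple summands of the positive powers of $V$ \cite[Lemma~2.1]{Gal26}. A fusion category is \emph{integral} if all its objects have integer dimension.

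\begin{lemma}\label{lem:integrality}
Let $X=\bigoplus_iY_i$ be a nonzero object of a braided fusion category, with the $Y_i$ simple, and let $T:=\bigoplus_iY_i\otimes Y_i^*$. The following are equivalent: $\langle X\rangle$ is weakly integral; every $Y_i$ is weakly integral; $\langle T\rangle$ is integral.
\end{lemma}

\begin{proof}
The first condition implies the second by \cite[Proposition~9.6.9(i)]{EGNO15}. The second makes $d_T$ an integer, and then all the summands of the powers of $T$ have integer dimension. Finally, a simple object $V$ of $\langle X\rangle$ is a summand of some $Y_{i_1}\otimes\dots\otimes Y_{i_n}$, so that $V\otimes V^*$ is a summand of $T^{\otimes n}$. If $\langle T\rangle$ is integral, then every $d_V^2$ is an integer, and so is their sum.
\end{proof}

\subsection{Transparent objects}\label{subsec:transparent}
An object $V$ of a braided fusion category $\cC$ is \emph{transparent} if $c_{U,V}c_{V,U}=\id$ for all $U$. When $\cC=\langle X\rangle$, it suffices to check this for $U=X$. The \emph{transparent part} of an object is the sum of its transparent simple subobjects. We call $\cC$ \emph{reduced} if it is nondegenerate or slightly degenerate, that is, if its transparent objects form the category of vector spaces or of super vector spaces. In the second case the odd line is denoted by $\psi$. It satisfies $c_{\psi,\psi}=-\id$, and $\psi\otimes Y\not\cong Y$ for every simple $Y$ \cite[Proposition~2.6(i)]{ENO11}. In the first case all references to $\psi$ are to be ignored.

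For arbitrary $\cC$, let $\operatorname{Rep}(G)$ be the maximal Tannakian subcategory of transparent objects, and let $\overline\cC$ be the de-equivariantization. Then $\overline\cC$ is a reduced braided fusion category, and
\begin{equation}\label{eq:reduction}
\cC\simeq\overline\cC^{\,G},\qquad\FPdim(\cC)=|G|\,\FPdim(\overline\cC)
\end{equation}
\cite[Section~4.2, Proposition~4.30]{DGNO10}. The forgetful functor $\cC\to\overline\cC$ is braided, faithful and surjective. Hence the image $\overline X$ of a generator $X$ of $\cC$ generates $\overline\cC$, and $\rho_n^X$ and $\rho_n^{\overline X}$ have the same kernel.

\subsection{The category generated by the braiding}\label{subsec:braids}

\begin{theorem}[{Godfard \cite[Theorem~1.1]{God25}}]\label{thm:godfard}
For simple objects $Y,Y_1,\dots,Y_n$ of a braided fusion category, the representation of the pure braid group on $\Hom(Y,Y_1\otimes\dots\otimes Y_n)$ is semisimple.
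\end{theorem}

Fix a nonzero object $X$ of $\cC$. The pure braid group has finite index in $B_n$, so the representations $\Hom(Y,X^{\otimes n})$ of $B_n$ are semisimple. Their direct sum is a faithful module over $A_n=\rho^X_n(\C B_n)$, and therefore $A_n$ is semisimple. This is our only use of Theorem~\ref{thm:godfard}, and for unitary categories it is elementary. We put $A_0=A_1=\C$.

Consider the braided monoidal category with objects $x^{\otimes n}$, $n\geq0$, with $\End(x^{\otimes n})=A_n$, and with no nonzero morphisms between different powers. Let $\cP$ be its completion under finite direct sums and direct summands. It is a semisimple braided monoidal category, and $x\mapsto X$ extends to a faithful braided functor $\cP\to\cC$, $a\mapsto X_a$. We use the same letter for a morphism of $\cP$ and for its image. An object is \emph{homogeneous of degree $n$} if it is a summand of a sum of copies of $x^{\otimes n}$. Let $\Lambda_n$ be a set of representatives of the simple objects of degree $n$, and let $\Lambda:=\bigsqcup_n\Lambda_n$. The spaces $\Hom_\cP(\lambda,x^{\otimes n})$, $\lambda\in\Lambda_n$, are the distinct simple $A_n$-modules. Thus $\Lambda_n$ is finite, and
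\begin{equation}\label{eq:decomposition}
\Hom_\cC(Y,X^{\otimes n})\cong\bigoplus_{\lambda\in\Lambda_n}\Hom_\cP(\lambda,x^{\otimes n})\otimes\Hom_\cC(Y,X_\lambda).
\end{equation}

\begin{lemma}\label{lem:chi}
If $X$ has a localization, there is an integer-valued function $\chi$ on the isomorphism classes of $\cP$ which is additive on direct sums, multiplicative on tensor products, and positive on nonzero objects.
\end{lemma}

\begin{proof}
The rule $\rho_n^X(b)\mapsto\rho_n^R(b)$ defines injective homomorphisms $A_n\to\End(W^{\otimes n})$. They respect tensor products, since they do so on braids. They extend to a faithful linear monoidal functor from $\cP$ to vector spaces. Let $\chi(a)$ be the dimension of the image of $a$.
\end{proof}

\subsection{Algebras}\label{subsec:algebras}
Let $\cB$ be a braided fusion category with braiding $\beta$. We consider unital associative algebras in the semisimple category $\Ind\cB$ of arbitrary direct sums of objects of $\cB$. An object is \emph{finite} if it lies in $\cB$, and its \emph{invariants} are $M^\inv:=\Hom(\one,M)$. Modules are right modules. For subobjects $U,V$ of an algebra with multiplication $m$ we put $UV:=m(U\otimes V)$. The algebra is \emph{commutative} if $m\beta=m$; then $UV=VU$ and all ideals are two-sided. It is \emph{finitely generated} if it is generated by a finite subobject.

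We use the main theorem of Coulembier, Stroi\'nski and Zorman \cite{CSZ25} in the following form: \emph{a finite algebra without nonzero nilpotent ideals is a finite product of simple algebras, and its category of modules is semisimple}. Its category of bimodules is then semisimple as well \cite[Proposition~2.7]{DMNO13}. The usual proof of Wedderburn's principal theorem gives the next lemma.

\begin{lemma}\label{lem:lifting}
Let $Q\to L$ be a surjection of finite algebras with nilpotent kernel $N$, and suppose that $L$ has no nonzero nilpotent ideals. Then it has a section which is a homomorphism of algebras.
\end{lemma}

\begin{proof}
By induction we may assume that $N^2=0$, so that $N$ is an $L$-bimodule. For a section $s$ in $\cB$, the morphism $m(s\otimes s)-sm\colon L\otimes L\to N$ is a Hochschild cocycle. The bar complex is a projective resolution of the bimodule $L$, and the category of bimodules is semisimple. Hence this cocycle is a coboundary, and $s$ can be corrected to a multiplicative section. It sends the unit to an idempotent of $Q^\inv$ that is congruent to $1$ modulo a nilpotent ideal, hence to $1$.
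\end{proof}

\subsection{Unitarizable fusion categories}\label{subsec:unitarizable}
Every braiding of a unitary fusion category is unitary \cite[Theorem~3.2]{Gal14}. The class of unitarizable fusion categories is closed under the following operations.
\begin{enumerate}[label=\textup{(U\arabic*)}]
\item Fusion subcategories and Morita equivalence. For the latter, a connected separable algebra in a unitary fusion category is isomorphic to a Q-system \cite{CGGH23}, and the bimodules over a Q-system form a unitary category.
\item Faithfully graded extensions by finite groups. This is \cite[Theorem~5.17]{GHR13} together with \cite[Lemma~5.4]{Gal26}; see the proof of \cite[Proposition~5.5]{Gal26}.
\item Equivariantization, since $\cK^G$ is Morita equivalent to the extension $\cK\rtimes G$ \cite[Proposition~3.2]{Nik08}.
\item Passage to the target of a surjective tensor functor $\cK\to\cK'$. Indeed, up to reversing the tensor product, $\cK'$ is a fusion subcategory of the dual of $\cK$ with respect to the module category $\cK'$ \cite[Proposition~5.3]{ENO05}.
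\end{enumerate}

%======================================================================
\section{Commutative algebras in a braided fusion category}\label{sec:algebras}

In this section $\cB$ is any braided fusion category, $P$ is the direct sum of its simple objects, and $S$ is a finitely generated commutative algebra in $\Ind\cB$. The module $P\otimes S$ is a compact projective generator of the category of $S$-modules. Hence $M\mapsto\Hom(P,M)$ is an equivalence onto the category of right modules over the ordinary algebra
\[
H:=\End_S(P\otimes S)=\Hom(P,P\otimes S),\qquad uv=(1\otimes m)(u\otimes1)v .
\]
For a subobject $V\subseteq S$ put $H_V:=\Hom(P,P\otimes V)$. Then
\begin{equation}\label{eq:HV}
H_{UV}=H_UH_V .
\end{equation}
Indeed, a morphism $P\to P\otimes UV$ lifts to $P\otimes U\otimes V$. Decomposing $P\otimes U$ into simple objects, we can write the lift as a finite sum of morphisms $(u\otimes1)v$ with $u\in H_U$ and $v\in H_V$.

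The next proof compares $n!$ with an exponential function, as in Regev's work on polynomial identities \cite{Reg72}. See \cite{EP24} for another use of this comparison in braided categories.

\begin{lemma}\label{lem:PI}
The algebra $H$ is finitely generated and satisfies a polynomial identity.
\end{lemma}

\begin{proof}
If a finite subobject $V$ contains the unit and generates $S$, then the finite-dimensional space $H_V$ generates $H$, by \eqref{eq:HV}.

Put $D:=P^*\otimes P$, and let $\widetilde u\colon D\to S$ be the mate of $u\in H$. Let $\Delta_n\colon D\to D^{\otimes n}$ insert $n-1$ coevaluations, and let $m_n$ be the iterated multiplication of $S$. The mate of $u_1\cdots u_n$ is $m_n(\widetilde u_1\otimes\dots\otimes\widetilde u_n)\Delta_n$. The morphism $m_n$ is invariant under braids, and the braiding is natural. Hence for each permutation $w$ there is a braid $b_w$, acting on $D^{\otimes n}$ and independent of the $u_i$, such that the mate of $u_{w(1)}\cdots u_{w(n)}$ is
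\[
m_n(\widetilde u_1\otimes\dots\otimes\widetilde u_n)\,b_w\Delta_n .
\]
The $n!$ morphisms $b_w\Delta_n$ lie in $\Hom(D,D^{\otimes n})$, whose dimension is at most $d_D^{\,n+1}$. For large $n$ they satisfy a nontrivial relation $\sum_w\alpha_wb_w\Delta_n=0$. Then $\sum_w\alpha_wu_{w(1)}\cdots u_{w(n)}=0$ for all $u_1,\dots,u_n\in H$.
\end{proof}

If a finitely generated $\C$-algebra satisfies a polynomial identity, then its simple modules are finite-dimensional \cite[Theorem~13.10.3]{MR01}, and its Jacobson radical is nilpotent by the theorem of Razmyslov, Kemer and Braun \cite{Bra84}.

\begin{proposition}\label{prop:null}
Let $I$ be an ideal of $S$.
\begin{enumerate}
\item If every surjection from $S$ onto a finite simple algebra vanishes on $I$, then $I$ is nilpotent.
\item Some power of $I$ is contained in the ideal $I^\inv S$ generated by the invariants of $I$.
\end{enumerate}
\end{proposition}

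\begin{proof}
(a) Let $M$ be a simple $S$-module. It is finite, because $\Hom(P,M)$ is a simple $H$-module. Its annihilator is the kernel of the mate $S\to{}^*M\otimes M$ of the action, so the quotient $L$ of $S$ by the annihilator is finite. Every nonzero ideal $N$ of $L$ satisfies $MN=M$. Hence a product of nonzero ideals of $L$ is nonzero, and $L$ is simple by Subsection~\ref{subsec:algebras}. By hypothesis $MI=0$. Thus $H_I$ annihilates every simple $H$-module, and it is nilpotent. By \eqref{eq:HV}, so is $I$.

(b) The image of $I$ in $S/I^\inv S$ has no nonzero invariants. The same holds for its image in any simple quotient algebra, which is therefore a proper ideal, hence zero. Apply (a) to $S/I^\inv S$.
\end{proof}

The commutative ring $S^\inv$ acts on every $S$-module. Hilbert's argument for rings of invariants now applies.

\begin{theorem}\label{thm:hilbert}
Suppose that $S=\bigoplus_{n\geq0}S_n$ is graded, that $S_0=\one$, and that $S$ is generated by the finite object $S_1$.
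\begin{enumerate}
\item The $\C$-algebra $S^\inv$ is finitely generated, and $\Hom(V,S)$ is a finitely generated $S^\inv$-module for every $V\in\cB$.
\item Let $M$ be a quotient of a module $V\otimes S$ with $V\in\cB$, and let $I$ be an ideal with $MI=M$. Then $M$ is annihilated by an element of $1+I^\inv$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Apply Proposition~\ref{prop:null}(b) to the ideal $\bigoplus_{n>0}S_n$. For some $n_0$, the finite object $S_{n_0}$ lies in an ideal generated by finitely many homogeneous invariants $f_1,\dots,f_s$ of positive degree. This ideal contains $S_n$ for all $n\geq n_0$. By induction on the degree, $\Hom(V,S)$ is generated over $\C[f_1,\dots,f_s]$ by the finite-dimensional space $\bigoplus_{n<n_0}\Hom(V,S_n)$. The case $V=\one$ gives the assertion about $S^\inv$.

(b) By Proposition~\ref{prop:null}(b), $M=MI^\inv$. The $S^\inv$-module $\Hom(P,M)$ is a quotient of $\Hom(V^*\otimes P,S)$, so it is finitely generated. The claim is Nakayama's lemma for this module.
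\end{proof}

%======================================================================
\section{The algebra of matrix coefficients}\label{sec:coefficients}

Let $X$ be a nonzero object of a braided fusion category $\cC$. Let $\cC^\rev$ be $\cC$ with the braiding $c_{V,U}^{-1}$, and put $\cB:=\cC\boxtimes\cC^\rev$, with braiding $\beta$. We write $U_+:=U\boxtimes\one$ and $U_-:=\one\boxtimes U$, and similarly for morphisms.

\subsection{Matrices over a commutative algebra}\label{subsec:matrices}
For a commutative algebra $Q$ in $\Ind\cB$, let $\cB_Q$ be the category of free $Q$-modules on the objects of $\cB$. Thus a morphism $u\colon A\to A'$ in $\cB_Q$ is a morphism $A\to A'\otimes Q$, or equivalently a module map $A\otimes Q\to A'\otimes Q$. The category $\cB_Q$ is monoidal, and the tensor product of $u$ and $v\colon B\to B'$ is
\begin{equation}\label{eq:tensor}
(1\otimes1\otimes m)(1\otimes\beta_{Q,B'}\otimes1)(u\otimes v).
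\end{equation}
The functor $\cB\to\cB_Q$ is monoidal, so duals in $\cB$ are duals in $\cB_Q$. By \eqref{eq:tensor} and the hexagon identity, $\beta_{A,B}$ is natural in its \emph{first} variable for all morphisms of $\cB_Q$.

\begin{lemma}\label{lem:braiding}
For all morphisms $f\colon U_+\to U'_-$ and $h\colon V_+\to V'_-$ of $\cB_Q$,
\[
(h\otimes f)\,(c_{U,V})_+=(c_{U',V'})_-\,(f\otimes h).
\]
\end{lemma}

\begin{proof}
Naturality in the first variable, applied to $f$ and to $h$, gives
\[
(1\otimes f)(c_{U,V})_+=\beta_{U'_-,V_+}(f\otimes1),\qquad (c_{U',V'})_-^{-1}(h\otimes1)=(1\otimes h)\beta_{V_+,U'_-}.
\]
The two mixed braidings are inverse to each other. Compose the first identity with $h\otimes1$ and substitute the second.
\end{proof}

Let $\cC(Q)$ be the category of pairs $(U,h)$, where $U\in\cC$ and $h\colon U_+\to U_-$ is a morphism of $\cB_Q$, called the \emph{matrix} of the pair. A morphism $(U,h)\to(V,k)$ is a morphism $f\colon U\to V$ of $\cC$ with $kf_+=f_-h$. This is an abelian monoidal category, whose kernels and cokernels are computed in $\cC$. By Lemma~\ref{lem:braiding}, the braiding of $\cC$ is a braiding of $\cC(Q)$. If $h$ is invertible, then $(U^*,(h^{-1})^*)$ is a left dual of $(U,h)$, and by means of the braiding it is also a right dual. A homomorphism of commutative algebras $\pi\colon Q\to Q'$ induces monoidal functors $\cB_Q\to\cB_{Q'}$ and $\cC(Q)\to\cC(Q')$, and we write $h^\pi$ for the image of $h$.

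A morphism $f\colon U_+\to U'_-$ of $\cB_Q$ has a mate $\widetilde f\colon U\boxtimes U'^*\to Q$. For $f$ and $h$ as in Lemma~\ref{lem:braiding}, formula \eqref{eq:tensor} gives
\begin{equation}\label{eq:mate-tensor}
\widetilde{f\otimes h}=m\,(\widetilde f\otimes\widetilde h)\,(1\boxtimes c_{V'^*,U'^*}).
\end{equation}
For a morphism $f\colon(U,h)\to(V,k)$ of $\cC(Q)$ we have
\begin{equation}\label{eq:dinatural}
\widetilde k\,(f\boxtimes1)=\widetilde h\,(1\boxtimes f^*).
\end{equation}
The \emph{coefficient object} $\Cf(U,h)\subseteq Q$ is the image of $\widetilde h$. It depends only on the isomorphism class of $(U,h)$. By \eqref{eq:dinatural} and \eqref{eq:mate-tensor}, $\Cf$ takes direct sums to sums and tensor products to products.

\subsection{The universal matrix}\label{subsec:universal}
From now on, $S$ is the quotient of the tensor algebra of $X\boxtimes X^*$ whose component $S_n$ is the object of $B_n$-coinvariants of $(X\boxtimes X^*)^{\otimes n}$. It is the free commutative algebra on $X\boxtimes X^*$, and Theorem~\ref{thm:hilbert} applies to it. Let $g\colon X_+\to X_-$ be the morphism of $\cB_S$ whose mate is the inclusion of $S_1$. Every matrix on $X$ over a commutative algebra $Q$ is $g^\pi$ for a unique homomorphism $\pi\colon S\to Q$.

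Since braids are morphisms of $\cC(S)$, the assignment $x\mapsto(X,g)$ extends to a braided functor $\cP\to\cC(S)$, $a\mapsto(X_a,g_a)$. We put $\Cf(a):=\Cf(X_a,g_a)$.

\begin{proposition}\label{prop:peter-weyl}
The morphisms $\widetilde g_\lambda$ define an isomorphism $\bigoplus_{\lambda\in\Lambda}X_\lambda\boxtimes X_\lambda^*\cong S$.
\end{proposition}

\begin{proof}
In degree $n$ the morphism is surjective, because $S_n=\Cf(x)^n=\Cf(x^{\otimes n})=\sum_{\lambda\in\Lambda_n}\Cf(\lambda)$. It remains to compare the multiplicities of a simple object $Y\boxtimes Y'^*$. Its multiplicity in $S_n$ is the dimension of the space of coinvariants of
\[
\Hom(Y,X^{\otimes n})\otimes\Hom(Y'^*,(X^*)^{\otimes n}),
\]
where $\sigma_i$ acts on the second factor by the inverse braiding. Since $(c_{X,X})^*=c_{X^*,X^*}$, duality identifies this factor with $\Hom(X^{\otimes n},Y')$, on which $\sigma_i$ acts by composition with $\sigma_{n-i}^{-1}$. The automorphism $\sigma_i\mapsto\sigma_{n-i}$ of $B_n$ is inner, so the second factor is the dual of the representation $\Hom(Y',X^{\otimes n})$. By \eqref{eq:decomposition}, the space of coinvariants has dimension $\sum_{\lambda\in\Lambda_n}\dim\Hom(Y,X_\lambda)\dim\Hom(Y',X_\lambda)$, as required.
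\end{proof}

We use this isomorphism as an identification, so that $\Cf(\lambda)=X_\lambda\boxtimes X_\lambda^*$.

\begin{corollary}\label{cor:faithful}
Let $\Sigma\subseteq\Lambda$, and let $\pi\colon S\to Q$ be a homomorphism of commutative algebras which is injective on $\bigoplus_{\lambda\in\Sigma}\Cf(\lambda)$. Then the objects $(X_\lambda,g_\lambda^\pi)$, $\lambda\in\Sigma$, are simple and pairwise nonisomorphic in $\cC(Q)$.
\end{corollary}

\begin{proof}
Their coefficient objects are distinct, so they are not isomorphic. Let $f\colon(V,h)\to(X_\lambda,g^\pi_\lambda)$ be injective, with $V\neq0$. By \eqref{eq:dinatural}, $\widetilde h(1\boxtimes f^*)=\pi\widetilde g_\lambda(f\boxtimes1)$, which is injective. Hence $f^*$ is injective, and $f$ is an isomorphism.
\end{proof}

\subsection{A substitute for the determinant}\label{subsec:determinant}
Regard $g$ and its dual in $\cB_S$ as module maps
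\[
g\colon X_+\otimes S\to X_-\otimes S,\qquad g^*\colon X^*_-\otimes S\to X^*_+\otimes S .
\]
Let $J$ and $J'$ be the annihilators of their cokernels. Thus the ideal $J$ is the largest subobject of $S$ with $X_-\otimes J\subseteq\im g$, and similarly for $J'$.

\begin{lemma}\label{lem:invertible}
Let $\pi\colon S\to Q$ be a surjection onto a finite algebra. The following are equivalent: $g^\pi$ is invertible; $\pi(J)=Q$; $\pi(J')=Q$. These conditions hold for some $\pi$ with $Q\neq0$.
\end{lemma}

\begin{proof}
The objects $X_+\otimes Q$ and $X_-\otimes Q$ have the same Frobenius--Perron dimension. Hence the module map $g^\pi$ is invertible as soon as it is injective or surjective. If $\pi(J)=Q$, it is surjective. Conversely, if it is surjective, then $M:=\operatorname{coker}g$ satisfies $M=M\ker\pi$. By Theorem~\ref{thm:hilbert}(b), $J$ contains an invariant $f$ with $\pi(f)=1$. The same argument applies to $g^*$ and $J'$, and $g^\pi$ is invertible if and only if its dual is.

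For the last assertion, consider the central functor $\cB\to\cC$, $U\boxtimes V\mapsto U\otimes V$. There is a nonzero finite commutative algebra $A$ in $\cB$ whose category of modules is equivalent to $\cC$, in such a way that this functor is the free module functor \cite[Lemma~3.5 and its proof]{DMNO13}. Both $X_+$ and $X_-$ are sent to $X$. Hence there is an invertible matrix on $X$ over $A$, which is $g^\pi$ for some $\pi\colon S\to A$. Over the subalgebra $Q:=\pi(S)$ this matrix is still injective, and therefore invertible.
\end{proof}

\begin{proposition}\label{prop:determinant}
There are $n\geq1$, a simple object $\mu\in\Lambda_n$ with $\Cf(\mu)\subseteq J$, an object $a$ of $\cP$ of degree $n-1$, and a morphism $\mu\to a\otimes x$ of $\cP$ whose mate $X_\mu\otimes{}^*X\to X_a$ in $\cC$ is injective.
\end{proposition}

\begin{proof}
\emph{Step 1. Full subobjects.} Let $V\in\cC$. Call a subobject of $V_-\otimes S$ \emph{left full} if it is of the form $\bigoplus_\lambda X_\lambda\boxtimes D_\lambda$ with $D_\lambda\subseteq V\otimes X_\lambda^*$. Call a subobject of $V_+\otimes S$ \emph{right full} if it is of the form $\bigoplus_\lambda D_\lambda\boxtimes X^*_\lambda$ with $D_\lambda\subseteq V\otimes X_\lambda$.

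Let $a\in\cP$. The object $X_a$ is the sum of the images of the morphisms $j\colon\lambda\to a$ of $\cP$, and $\widetilde g_a(j\boxtimes1)=\widetilde g_\lambda(1\boxtimes j^*)$. Therefore, for any $k\colon D\to V\otimes X_a^*$, the image of $(1\otimes\widetilde g_a)(\id_{X_a}\boxtimes k)$ is left full, with
\begin{equation}\label{eq:D}
D_\lambda=\sum_{j\in\Hom_\cP(\lambda,a)}\im\bigl((1\otimes j^*)k\bigr).
\end{equation}
In the same way, using the morphisms $a\to\lambda$, the image of $(1\otimes\widetilde g_a)(k\boxtimes\id_{X_a^*})$ is right full for any $k\colon D\to V\otimes X_a$. By \eqref{eq:mate-tensor} and the case $V=\one$, a product of right full subobjects of $S$ is right full.

\emph{Step 2. The ideal $J$ is left full and $J'$ is right full.} Let $q_n\colon X^{\otimes n}\boxtimes(X^*)^{\otimes n}\to S_n$ be the quotient map. By \eqref{eq:mate-tensor}, $q_n=\widetilde g_{x^{\otimes n}}(1\boxtimes b_n^*)$, where $b_n\in A_n$ is the image of a braid. For $n\geq1$, the definitions of $g$ and of its dual give
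\begin{align*}
g\,(1\otimes q_{n-1})&=(1\otimes q_n)\bigl(\id_{X^{\otimes n}}\boxtimes(\coev\otimes1)\bigr),\\
g^*(1\otimes q_{n-1})&=(1\otimes q_n)\bigl((c_{X,X^*}\coev\otimes1)\boxtimes\id_{(X^*)^{\otimes n}}\bigr).
\end{align*}
By Step~1, $\im g=\bigoplus_\lambda X_\lambda\boxtimes D_\lambda$ is left full and $\im g^*$ is right full. The ideal $J$ is the kernel of the mate $S\to{}^*X_-\otimes\operatorname{coker}g$ of the quotient map. This mate is a direct sum of morphisms of the form $\id_{X_\lambda}\boxtimes k_\lambda$, so $J$ is left full. Likewise $J'$ is right full.

We record the objects $D_\lambda$. In degree zero $D_\lambda=0$. For $\lambda\in\Lambda_n$ with $n\geq1$, the braid $b_n$ can be absorbed into $j$ in \eqref{eq:D}. Hence $D_\lambda\subseteq X\otimes X_\lambda^*$ is the sum of the images of the morphisms $(1\otimes j^*)(\coev\otimes1)$, for $j\in\Hom_\cP(\lambda,x^{\otimes n})$. This morphism is the dual of the mate $j^\flat\colon X_\lambda\otimes{}^*X\to X^{\otimes(n-1)}$ of $j$.

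\emph{Step 3. Comparison of $J$ and $J'$.} By Lemma~\ref{lem:invertible}, a surjection from $S$ onto a finite simple algebra that vanishes on $J$ also vanishes on $J'$. Proposition~\ref{prop:null}(a), applied to $S/J$, gives $(J')^s\subseteq J$ for some $s\geq1$. The ideal $(J')^s$ is right full, and it is nonzero by the last assertion of Lemma~\ref{lem:invertible}. So $J$ contains $U\boxtimes X_\mu^*$ for some $\mu\in\Lambda$ and some nonzero $U\subseteq X_\mu$. Since $J$ is left full, it contains $X_\mu\boxtimes X_\mu^*$.

This means that $D_\mu=X\otimes X_\mu^*$. Thus $\mu$ has degree $n\geq1$, and the morphisms $j^\flat$ have no common kernel. Let $a$ be a sum of copies of $x^{\otimes(n-1)}$ indexed by a basis of $\Hom_\cP(\mu,x^{\otimes n})$. The morphism $\mu\to a\otimes x$ whose components are the elements of this basis has an injective mate.
\end{proof}

\subsection{Inverting the universal matrix}\label{subsec:inverting}

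\begin{proposition}\label{prop:Q}
There are homomorphisms of commutative algebras $\pi\colon S\to Q$ and $\iota\colon L\to Q$ and an integer $r\geq1$ with the following properties.
\begin{enumerate}
\item The matrix $g^\pi$ is invertible, and $\pi$ is injective on $J^r$.
\item The algebra $L$ is finite and has no nonzero nilpotent ideals, and there is an invertible matrix $g_L$ on $X$ over $L$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\fj:=J^\inv$ and $N:=\Hom(P,S)$. By Theorem~\ref{thm:hilbert}, $N$ is a finitely generated module over the finitely generated $\C$-algebra $S^\inv$. It has finitely many associated primes, each of which is an intersection of maximal ideals. So we can choose finitely many maximal ideals $\fm_i$, none containing $\fj$, such that every associated prime that does not contain $\fj$ lies in some $\fm_i$. Put
\[
Q_{i,k}:=S/\fm_i^kS\quad(k\geq1),\qquad Q:=\prod_{i,k}Q_{i,k},
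\]
where the product is taken in $\Ind\cB$, and let $\pi$ be the natural homomorphism.

(a) The algebra $Q_{i,k}$ is finite, and $J$ maps onto it because $\fj+\fm_i^k=S^\inv$. By Lemma~\ref{lem:invertible}, $g$ is invertible over each $Q_{i,k}$. Tensoring with an object of $\cB$ commutes with products, so $g^\pi$ is invertible.

Let $K:=\Hom(P,\ker\pi)=\bigcap_{i,k}\fm_i^kN$. By Krull's intersection theorem, the localization of $K$ at each $\fm_i$ is zero. The associated primes of $K$ are therefore associated primes of $N$ that lie in no $\fm_i$. They all contain $\fj$, and so a power of $\fj$ annihilates $K$. By the Artin--Rees lemma, $K\cap\fj^sN=0$ for large $s$, that is, $\pi$ is injective on $\fj^sS$. By Proposition~\ref{prop:null}(b), this ideal contains a power of $J$.

(b) Let $L_i$ be the quotient of $Q_{i,1}$ by its largest nilpotent ideal, and put $L:=\prod_iL_i$. The image $g_L$ of $g$ over $L$ is invertible. Each surjection $Q_{i,k}\to L_i$ has nilpotent kernel, so Lemma~\ref{lem:lifting} gives a homomorphism $L_i\to Q_{i,k}$. The composites $L\to L_i\to Q_{i,k}$ define $\iota$.
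\end{proof}

%======================================================================
\section{The object \texorpdfstring{$Z$}{Z} and the proof of Theorem~\ref{thm:main}}\label{sec:Z}

We keep the notation of Section~\ref{sec:coefficients}, and we now assume that $\cC=\langle X\rangle$ is reduced.

\subsection{The object \texorpdfstring{$Z$}{Z} as a centralizer}\label{subsec:centralizer}
Let $E:=X\otimes X^*$, which is an algebra in $\cC$ with multiplication $m_E:=1\otimes\ev\otimes1$, and let $E_0$ be its transparent part. The \emph{centralizer} of $E_0$ is the kernel of the mate $E\to{}^*E_0\otimes E$ of the commutator
\begin{equation}\label{eq:commutator}
m_E-m_E\,c_{E_0,E}\colon E_0\otimes E\longrightarrow E .
\end{equation}
It can be computed as follows. With the $Y_i$ of Theorem~\ref{thm:main}, write $X=\bigoplus_iY_i\otimes V_i$, where the $V_i$ are nonzero and transparent. The transparent part of $Y_i\otimes Y_j^*$ is zero for $i\neq j$. For $i=j$ it is $\one$, because $\psi\otimes Y_i\not\cong Y_i$. The $i$th diagonal block of $E$ is the tensor product of the algebras $Y_i\otimes Y_i^*$ and $V_i\otimes V_i^*$, and $E_0=\bigoplus_iV_i\otimes V_i^*$. Since $E_0$ contains the units of the diagonal blocks, its centralizer lies in the sum of these blocks. Since $V_i\otimes V_i^*$ is the endomorphism algebra of a super vector space, its center is $\one$. The centralizer of $E_0$ is therefore
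\[
Z=\bigoplus_iY_i\otimes Y_i^*\subseteq E .
\]

In the next two lemmas, $Q$ is any commutative algebra over which $X$ has an invertible matrix $h$.

\begin{lemma}\label{lem:transparent}
Let $Y$ and $Y'$ be simple objects of $\cC$, exactly one of which is transparent. Then every morphism $f\colon Y_+\to Y'_-$ of $\cB_Q$ is zero.
\end{lemma}

\begin{proof}
Put $\nu_V:=c_{X,V}c_{V,X}-\id_{V\otimes X}$, which is zero precisely when $V$ is transparent. Two applications of Lemma~\ref{lem:braiding} give
\[
(f\otimes h)(\nu_Y)_+=(\nu_{Y'})_-(f\otimes h).
\]
If $Y'$ is transparent, we cancel $1\otimes h$ and get $(f\otimes1)(\nu_Y)_+=0$. Hence $fp_+=0$, where $p\colon Y\otimes X\otimes{}^*X\to Y$ is the mate of $\nu_Y$. As $p$ is nonzero, it is a split surjection, and $f=0$. If $Y$ is transparent, then $(\nu_{Y'})_-(f\otimes1)=0$, and we conclude in the same way with the split injection $Y'\to Y'\otimes X\otimes X^*$ that is the mate of $\nu_{Y'}$.
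\end{proof}

\begin{lemma}\label{lem:Z}
\leavevmode
\begin{enumerate}
\item For every endomorphism $u$ of $X_+$ in $\cB_Q$, the morphism $\widehat u:=(u\otimes1)\coev\colon\one\to E_+$ factors through $(E_0)_+$.
\item The matrix $h\otimes(h^{-1})^*$ on $E$ restricts to a matrix on $Z$, and this restriction does not depend on the choice of the invertible matrix $h$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A component $\one\to Y_+$ of $\widehat u$, with $Y$ simple, has a mate $Y^*_+\to\one_-$. By Lemma~\ref{lem:transparent}, it vanishes unless $Y$ is transparent.

(b) With the matrix $h\otimes(h^{-1})^*$, the object $E$ is the tensor product of $(X,h)$ and its dual. So it is an algebra in $\cC(Q)$. By Lemma~\ref{lem:transparent}, $E_0$ is a direct summand of $E$ in $\cC(Q)$. Its matrix is therefore invertible, and it has duals in $\cC(Q)$. Hence \eqref{eq:commutator} and its mate are morphisms of $\cC(Q)$, and the kernel $Z$ is a subobject in $\cC(Q)$.

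Any other invertible matrix is $hu$, for an automorphism $u$ of $X_+$ in $\cB_Q$. We must show that $u\otimes(u^{-1})^*$ is the identity on $Z_+$, or equivalently that $u\otimes1$ and $1\otimes u^*$ agree on $Z_+$. We have
\[
u\otimes1=m_E(\widehat u\otimes\id_{E}),\qquad1\otimes u^*=m_E(\id_E\otimes\widehat u)=m_E\,c_{E_0,E}\,(\widehat u\otimes\id_E),
\]
where we omit the subscripts $+$. The last equality uses (a) and the naturality of $\beta$ in its first variable. The two morphisms agree on $Z_+$, because \eqref{eq:commutator} vanishes on $E_0\otimes Z$.
\end{proof}

We denote by $Z_Q$ the object of $\cC(Q)$ given by Lemma~\ref{lem:Z}(b).

\subsection{A common denominator}\label{subsec:denominator}
Fix $\mu$ as in Proposition~\ref{prop:determinant}, and $\pi\colon S\to Q$, $\iota\colon L\to Q$ and $r$ as in Proposition~\ref{prop:Q}. For $a\in\cP$ write $a_Q:=(X_a,g_a^\pi)$. Let $\cI_s$ be the full subcategory of $\cP$ formed by the direct summands of the objects $a\otimes\mu^{\otimes s}$, $a\in\cP$. It is closed under direct sums and under tensoring with objects of $\cP$, and $\cI_{s+1}\subseteq\cI_s$. Put
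\[
I_s:=\bigoplus_{\lambda\in\Lambda\cap\cI_s}\Cf(\lambda)=S\,\Cf(\mu)^s\subseteq J^s .
\]
The homomorphism $\pi$ is injective on $I_r$. By Corollary~\ref{cor:faithful}, the functor
\begin{equation}\label{eq:embedding}
\cI_r\longrightarrow\cC(Q),\qquad a\longmapsto a_Q,
\end{equation}
is fully faithful, and for $a\in\cI_r$ every subobject of $a_Q$ comes from a direct summand of $a$.

\begin{proposition}\label{prop:denominator}
There is an integer $r'\geq r$ with the following property. For every homogeneous $e\in\cI_{r'}$ and every $k\geq0$, there is an object $e_k\in\cI_r$, homogeneous of the same degree as $e$, with $(e_k)_Q\cong e_Q\otimes Z_Q^{\otimes k}$.
\end{proposition}

\begin{proof}
\emph{Step 1. One copy of $\mu$ absorbs one copy of $Z$.} Let $\mu\to a\otimes x$ be the morphism of Proposition~\ref{prop:determinant}. Since $x_Q$ has a two-sided dual $x_Q^*$, its mate is an injective morphism $\mu_Q\otimes x_Q^*\to a_Q$ of $\cC(Q)$. As $Z_Q\subseteq x_Q\otimes x_Q^*\cong x_Q^*\otimes x_Q$, the object $\mu_Q\otimes Z_Q$ embeds in $(a\otimes x)_Q$, and $a\otimes x$ has the same degree as $\mu$.

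Let $s\geq r$, and let $b\in\cI_{s+1}$ be homogeneous. It is a summand of $b'\otimes\mu$ for a homogeneous $b'\in\cI_s$, and so $b_Q\otimes Z_Q$ embeds in $(b'\otimes a\otimes x)_Q$. By the properties of \eqref{eq:embedding}, $b_Q\otimes Z_Q$ comes from an object of $\cI_s$ of the same degree as $b$.

\emph{Step 2. The coefficients of the powers of $Z$.} By Lemma~\ref{lem:Z}(b), we may compute $Z_Q$ with the matrix $g_L^\iota$ in place of $g^\pi$. Thus $Z_Q$ is the image of $Z_L$ under $\iota$, and all the objects $\Cf(Z_Q^{\otimes k})$ lie in the finite object $\iota(L)$. Hence there is an $l\geq0$ such that
\begin{equation}\label{eq:bounded}
\Cf(Z_Q^{\otimes k})\subseteq\sum_{i=0}^l\Cf(Z_Q^{\otimes i})\qquad\text{for all }k\geq0 .
\end{equation}

\emph{Step 3. Induction.} Put $r':=r+l+1$ and let $e_0:=e$. We show that $e_k$ exists and lies in $\cI_{r+1}$. For $k\leq l$ this follows from $k$ applications of Step~1. Suppose that it holds for some $k\geq l$. Step~1 gives $e_{k+1}\in\cI_r$, and by \eqref{eq:bounded}
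\[
\pi\bigl(\Cf(e_{k+1})\bigr)=\Cf(e_Q)\Cf\bigl(Z_Q^{\otimes(k+1)}\bigr)\subseteq\sum_{i=0}^l\pi\bigl(\Cf(e_i)\bigr)\subseteq\pi(I_{r+1}).
\]
Since $\pi$ is injective on $I_r$, we get $\Cf(e_{k+1})\subseteq I_{r+1}$. By Proposition~\ref{prop:peter-weyl}, every simple constituent of $e_{k+1}$ lies in $\cI_{r+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Apply Proposition~\ref{prop:denominator} to $e=\mu^{\otimes r'}$. Forgetting the matrices gives the first isomorphism in \eqref{eq:main}, and shows that $e_k\neq0$. The objects $e_k\otimes e_l$ and $e_0\otimes e_{k+l}$ lie in $\cI_r$, and their images in the braided category $\cC(Q)$ are both isomorphic to $e_Q^{\otimes2}\otimes Z_Q^{\otimes(k+l)}$. They are isomorphic because \eqref{eq:embedding} is fully faithful.
\end{proof}

%======================================================================
\section{Localizations of objects that are not simple}\label{sec:sufficiency}

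We use the following result of Galindo \cite[Corollary~3.3]{Gal26}. For a nonzero object $T$ of an integral fusion category $\cE$, there are a vector space $W$ of dimension $d_T\FPdim(\cE)$ and injective unital homomorphisms $\Phi^T_n\colon\End(T^{\otimes n})\to\End(W^{\otimes n})$ with $\Phi^T_{n+k}(f\otimes f')=\Phi^T_n(f)\otimes\Phi^T_k(f')$. If $\cE$ is unitary, they can be chosen to preserve adjoints.

In \cite[Section~4]{Gal26} this is applied to $T=X\otimes X^*$, and the dual strands are kept in a fixed order. We attach to each simple constituent its own dual instead. The dual strands must then be permuted, and we do this through a sorted position so that they contribute no monodromy.

\begin{proposition}\label{prop:sufficiency}
Let $X$ be a nonzero object such that $\langle X\rangle$ is weakly integral. Then $X$ has a localization. If $\langle X\rangle$ is also unitarizable, then $X$ has a unitary localization.
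\end{proposition}

\begin{proof}
Write $X=Y_1\oplus\dots\oplus Y_p$ with the $Y_i$ simple, repetitions being allowed, and put $T:=\bigoplus_iY_i\otimes Y_i^*$. By Lemma~\ref{lem:integrality}, $\cE:=\langle T\rangle$ is integral. For a word $w=w_1\cdots w_n$ in the letters $1,\dots,p$, put
\[
Y_w:=Y_{w_1}\otimes\dots\otimes Y_{w_n},\qquad\overline Y_w:=Y_{w_1}^*\otimes\dots\otimes Y_{w_n}^*,
\]
and let $T_w$ be the corresponding summand of $T^{\otimes n}$. Let $s_w\colon T_w\to Y_w\otimes\overline Y_w$ move the dual strands to the right by means of the braiding. By the hexagon identities,
\begin{equation}\label{eq:s}
s_{ww'}=(1\otimes c_{\overline Y_w,Y_{w'}}\otimes1)(s_w\otimes s_{w'}).
\end{equation}
Let $[w]$ be the nondecreasing rearrangement of $w$, and let $t_w\colon\overline Y_w\to\overline Y_{[w]}$ be the positive reduced braid of the shortest permutation that sorts $w$. The number of inversions of $ww'$ is the sum of those of $w$, of $w'$ and of $[w][w']$. Hence
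\begin{equation}\label{eq:t}
t_{ww'}=t_{[w][w']}\,(t_w\otimes t_{w'}).
\end{equation}

For $f\in A_n$, the component $f_{v,w}\colon Y_w\to Y_v$ is zero unless $[v]=[w]$. Let $\Psi_n(f)\in\End(T^{\otimes n})$ have the components
\[
\Psi_n(f)_{v,w}:=s_v^{-1}\,(f_{v,w}\otimes t_v^{-1}t_w)\,s_w\qquad\text{for }[v]=[w],
\]
and no others. Then $\Psi_n$ is an injective unital homomorphism. If $[v]=[w]$ and $[v']=[w']$, then $t_{vv'}^{-1}t_{ww'}=t_v^{-1}t_w\otimes t_{v'}^{-1}t_{w'}$ by \eqref{eq:t}. With \eqref{eq:s} and the naturality of the braiding, this gives $\Psi_{n+k}(f\otimes f')=\Psi_n(f)\otimes\Psi_k(f')$.

Put $R:=\Phi_2^T\Psi_2(c_{X,X})$. The injective homomorphism $\Phi^T_n\Psi_n$ sends $\rho_n^X(\sigma_i)$ to $R$ acting in positions $i$ and $i+1$. Hence $R$ is a Yang--Baxter operator and $\ker\rho^R_n=\ker\rho^X_n$.

If $\langle X\rangle$ is unitarizable, we transport the braiding to an equivalent unitary category. This does not change the kernels of the $\rho_n^X$. We choose the decomposition of $X$ orthogonal. The morphisms $s_w$ and $t_w$ are unitary, so $\Psi_2(c_{X,X})$ is unitary, and so is $R$.
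\end{proof}

%======================================================================
\section{Bounded images and unitarity}\label{sec:unitary}

\subsection{From bounded images to a unitary structure}

\begin{proposition}\label{prop:unitary}
A reduced braided fusion category $\cC$ in which every object has bounded images is unitarizable.
\end{proposition}

\begin{proof}
Let $X=\bigoplus_iY_i$ contain exactly one simple object from each orbit of $\psi\otimes-$, with $\psi$ chosen from the orbit of $\one$. If there is no $\psi$, take all the simple objects. Then $\cC=\langle X\rangle$, and we use the notation of Section~\ref{sec:Z}. Now $V_i=\one$ for all $i$, so $E_0$ is the sum of the units of the algebras $Y_i\otimes Y_i^*$.

\emph{Step 1. For $a\in\cP$, the $\one$-isotypic component of $X_a$ is a subobject of $a_Q$.} It suffices to treat $a=x^{\otimes n}$. Let $f\colon\one_+\to\psi_-$ be a morphism of $\cB_L$. Lemma~\ref{lem:braiding} gives $f\otimes f=-f\otimes f$. By \eqref{eq:mate-tensor}, the image of $\widetilde f$ generates an ideal of $L$ of square zero, and so $f=0$. Together with Lemma~\ref{lem:transparent}, this shows that $g_L^{\otimes n}$ preserves the $\one$-isotypic component. Now $g^\pi=g_L^\iota u$ for an automorphism $u$ of $X_+$ in $\cB_Q$. By Lemma~\ref{lem:Z}(a), $u$ is a $Q^\inv$-linear combination of the projections onto the $Y_i$. Hence $u^{\otimes n}$ preserves all isotypic components, and the claim follows.

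\emph{Step 2. An invertible object.} Let $e$ be a positive power of $\mu^{\otimes r'}$ such that $X_e$ contains $\one$. By Step~1 and the properties of \eqref{eq:embedding}, $e$ has a summand $v$ with $X_v\cong\one^{\oplus N}$, $N\geq1$. The braiding of $v$ with itself is the flip, so the antisymmetrizer is an idempotent endomorphism of $v^{\otimes N}$ in $\cP$. Its image is a homogeneous object $\delta\in\cI_{r'}$ with $X_\delta\cong\one$. We fix such an isomorphism. Then $\delta_Q=(\one,\varphi)$, where $\varphi\in Q^\inv$ is invertible because $g^\pi$ is. Tensoring with $\delta_Q$ is the autoequivalence $(U,h)\mapsto(U,\varphi h)$ of $\cC(Q)$.

\emph{Step 3. A fusion category.} By Proposition~\ref{prop:denominator}, the objects $\delta_Q\otimes Z_Q^{\otimes k}$ come from objects of $\cI_r$ of one fixed degree. Hence the objects $Z_Q^{\otimes k}$ are semisimple, and together they have finitely many simple constituents. Let $\cZ$ be the full subcategory of $\cC(Q)$ formed by the finite sums of these constituents. The pairing $\ev\,c_{X,X^*}\,m_E\colon Z\otimes Z\to\one$ is a morphism of $\cC(Q)$. It is the orthogonal sum of nondegenerate pairings on the objects $Y_i\otimes Y_i^*$, so $Z_Q$ is self-dual. Therefore $\cZ$ is a fusion category.

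\emph{Step 4. The category $\cZ$ is unitarizable.} The bounded group $\rho_n^X(B_n)$ preserves an inner product on a faithful $A_n$-module. So $A_n$ is a $C^*$-algebra with $\rho_n^X(b)^\dagger=\rho_n^X(b^{-1})$ for $b\in B_n$, and these involutions are compatible with tensor products. Every idempotent of a $C^*$-algebra is equivalent to a projection. We may thus regard $\cP$ as a monoidal $C^*$-category with a unitary braiding.

Let $\cZ'$ have as objects the pairs $(a,k)$, with $a\in\cI_r$ and $k\geq0$, such that $(X_a,\varphi^{-k}g_a^\pi)$ lies in $\cZ$. Its morphisms are those of $\cZ$, its tensor product is $(a\otimes b,k+l)$, and its unit is $(\delta,1)$. By Step~3, $\cZ'$ is tensor equivalent to $\cZ$. For $s\geq k,l$, the fully faithful functor \eqref{eq:embedding} identifies
\[
\Hom_{\cZ'}\bigl((a,k),(b,l)\bigr)=\Hom_\cP\bigl(a\otimes\delta^{\otimes(s-k)},\,b\otimes\delta^{\otimes(s-l)}\bigr).
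\]
Increasing $s$ by one replaces $f$ by $f\otimes\id_\delta$. The adjoints of $\cP$ therefore define a $C^*$-structure on $\cZ'$ that does not depend on $s$. Under these identifications, the tensor product of two morphisms of $\cZ'$ is their tensor product in $\cP$, conjugated by the braidings that move the copies of $\delta$ to the right. The unit constraints are also given by such braidings, and the associativity constraints are those of $\cP$. All these morphisms are unitary, so $\cZ'$ is a unitary fusion category.

\emph{Step 5. Conclusion.} The forgetful functor is a surjective tensor functor from $\cZ$ to $\langle Z\rangle$. By the choice of $X$, the latter is the adjoint subcategory $\cC_\ad$, generated by all the objects $Y\otimes Y^*$ with $Y$ simple. By (U4), $\cC_\ad$ is unitarizable. It is the neutral component of the universal grading of $\cC$, so $\cC$ is unitarizable by (U2).
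\end{proof}

\subsection{Proofs of the results stated in the introduction}
In both proofs we put $\cC:=\langle X\rangle$.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:bounded}}]
(a) If $\cC$ is unitarizable, the images are bounded because the braiding is unitary. Conversely, suppose that $X$ has bounded images. By Subsection~\ref{subsec:transparent} and (U3), we may replace $X$ by $\overline X$ and assume that $\cC$ is reduced. Every object of $\cC$ is a summand of some $U=\bigoplus_iX^{\otimes k_i}$. The pure braid group preserves each summand $X^{\otimes k_{i_1}}\otimes\dots\otimes X^{\otimes k_{i_n}}$ of $U^{\otimes n}$ and acts on it by cabled braids, so its image is bounded. Since it has finite index, $U$ and its summands have bounded images. Now apply Proposition~\ref{prop:unitary}.

(b) We combine (a) with the Galois argument used in \cite[Section~4]{ABCPT26}. For a field automorphism $\gamma$ of $\C$, the conjugate category $\cC^\gamma$ has the same fusion rules as $\cC$ and is generated by an object with finite images. By (a) it is unitarizable, so its categorical dimension equals its Frobenius--Perron dimension. Thus
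\[
\gamma(\dim\cC)=\dim(\cC^\gamma)=\FPdim(\cC^\gamma)=\FPdim(\cC)
\]
for every $\gamma$. It follows that the algebraic integer $\FPdim(\cC)=\dim\cC$ is rational, hence an integer. Proposition~\ref{prop:sufficiency} gives a unitary localization.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:classification}}]
The two forms of the condition in (a) are equivalent by Lemma~\ref{lem:integrality}. The conditions in (a) and (b) are sufficient by Proposition~\ref{prop:sufficiency}.

Suppose that $X$ has a localization. It is also a localization of $\overline X$, and by \eqref{eq:reduction} we may assume that $\cC$ is reduced. Let $\chi$ be the function of Lemma~\ref{lem:chi}, and let $e_k$ be the objects of Theorem~\ref{thm:main}, of degree $n$. The second isomorphism in \eqref{eq:main} gives $\chi(e_k)=\chi(e_0)z^k$, where $z:=\chi(e_1)/\chi(e_0)$ is a positive rational number. The first gives $d_{X_{e_k}}=d_{X_{e_0}}d_Z^{\,k}$. The functions $a\mapsto\chi(a)$ and $a\mapsto d_{X_a}$ are additive, and they are positive on the finite set $\Lambda_n$. Hence there is a constant $C>0$ with
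\[
C^{-1}\leq\frac{\chi(e_k)}{d_{X_{e_k}}}=\frac{\chi(e_0)}{d_{X_{e_0}}}\Bigl(\frac z{d_Z}\Bigr)^k\leq C\qquad\text{for all }k\geq0 .
\]
Therefore $d_Z=z$ is rational, and hence it is an integer. Then so is the dimension $d_{Y_i}^2$ of each summand $Y_i\otimes Y_i^*$ of $Z$. Every simple constituent of $X$ is isomorphic to some $Y_i$ or $\psi\otimes Y_i$, so it is weakly integral. This proves (a).

If the localization is unitary, then the isomorphism $A_n\cong\rho^R_n(\C B_n)$ shows that $X$ has bounded images. By Theorem~\ref{thm:bounded}(a), $\langle X\rangle$ is unitarizable. This proves (b).
\end{proof}

Corollary~\ref{cor:RW} is the case of Theorem~\ref{thm:classification} in which $X$ is simple, since the fusion subcategories of a unitary category are unitary.

\end{document}
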